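\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\Q}{\mathcal Q}
\newcommand{\HH}{\mathcal H}
\newcommand{\I}{\mathcal I}
\newcommand{\V}{\mathcal V}
\newcommand{\hol}{\operatorname{hol}}

\begin{document}

\title[Historic behavior for horocycle flows]{Historic behavior for horocycle flows on moduli spaces of translation surfaces}
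\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 37D40, 37A17, 32G15. Secondary: 37B20.}
\keywords{Historic behavior; Irregular set; Horocycle flow; Translation surface; Teichm\"uller curve; Earthquake flow}

\begin{abstract}
We prove that, in every stratum of translation surfaces of genus at least two, the horocycle orbit of a Baire generic surface has historic behavior. This was known for the two strata of genus two. More generally, on an $\mathrm{SL}_2(\R)$-orbit closure defined over $\mathbb Q$, historic behavior is generic if and only if the rank is at least two. The reason is that such an orbit closure contains horocycle orbits which are dense and yet equidistribute on a Teichm\"uller curve. As an application, we show that the generic orbit of the earthquake flow has historic behavior in every genus.
\end{abstract}

\maketitle

\section{Introduction}

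\subsection{Historic behavior}

Let $(u_s)_{s\in\R}$ be a continuous flow on a locally compact separable metric space $Y$. For $y\in Y$ and $R\neq 0$ put
$$m_R(y)=\frac1R\int_0^R\delta_{u_sy}\,ds,$$
and let $\V(y)$ be the set of probability measures on which $m_R(y)$ accumulates, in the weak$^*$ topology, as $R\to+\infty$. The orbit of $y$ \emph{equidistributes} with respect to $m$ if $m_R(y)\to m$. The \emph{irregular set} of an observable $\varphi\in C_c(Y)$ is
$$\I(\varphi)=\Big\{y\in Y\colon \lim_{R\to+\infty}\frac1R\int_0^R\varphi(u_sy)\,ds \text{ does not exist}\Big\},$$
and its points are said to have \emph{historic behavior} \cite{Ru}. Every invariant probability measure gives this set measure zero, but it may be Baire generic. Extending \cite{CV}, Carvalho, Coelho, Salgado and Varandas gave a criterion for this which does not need compactness. For flows it reads as follows.

\begin{theorem}\cite[Theorem~A]{CCSV}\label{t:CCSV}
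Suppose that there are dense sets $A,B\subset Y$ and $\varepsilon>0$ such that, for all $(a,b)\in A\times B$, some accumulation value of the averages of $\varphi$ along the orbit of $a$ differs by more than $\varepsilon$ from some accumulation value along the orbit of $b$. Then $\I(\varphi)$ is Baire generic.
\end{theorem}

The difficulty is to find $A$ and $B$. In \cite{CCSV} they come mostly from some form of hyperbolicity: stable sets, pre-orbits, specification, or an abundance of fully supported ergodic measures. Parabolic flows offer none of these, and may behave in the opposite way. By Ratner's theorem \cite{Ra}, every orbit of a unipotent flow on a homogeneous space of finite volume equidistributes in its closure, so these flows have no historic behavior at all. In this paper we determine on which side the horocycle flows on strata of translation surfaces lie.

\subsection{Genericity of historic behavior for horocycle flows}

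The group $G=\mathrm{SL}_2(\R)$ acts on each stratum $\HH$ of translation surfaces of area one and genus $g$. Write
$$a_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad u^-_s=\begin{pmatrix}1&0\\s&1\end{pmatrix}.$$
The \emph{horocycle flow} is the action of $U=\{u_s\colon s\in\R\}$. By an \emph{orbit closure} we always mean the closure $\M$ of a $G$-orbit. Eskin, Mirzakhani and Mohammadi \cite{EM,EMM} proved that $\M$ is linear in period coordinates and carries a natural invariant probability measure $\mu_\M$. Its \emph{rank} is half the dimension of its tangent space in absolute cohomology, and $\M$ is \emph{arithmetic} if it is defined by rational equations. A connected component of a stratum is an arithmetic orbit closure of rank $g$. Closed $G$-orbits, which we call \emph{Teichm\"uller curves}, have rank one.

Theorems of Ratner type for the horocycle flow hold on several orbit closures of rank one \cite{DS,EMaMo,BSW}. On the other hand, Chaika, Smillie and Weiss \cite{CSW} proved that historic behavior is generic in $\HH(1,1)$, and Chaika, Khalil and Smillie \cite{CKS} obtained historic behavior in $\HH(2)$. These two works rest, respectively, on a particular locus of torus covers and on the orbit of the regular octagon. To our knowledge, genericity was not known in any stratum of genus at least three. Our first result settles all strata.

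\begin{maintheorem}\label{t:A}
Let $\M$ be an arithmetic orbit closure, endowed with the horocycle flow.
\begin{itemize}
\item[$(i)$] If $\M$ has rank at least two, then it contains infinitely many Teichm\"uller curves $\N_1,\N_2,\dots$, with dense union, such that
$$\V(x)\supset\{\mu_\M,\ \mu_{\N_1},\ \mu_{\N_2},\dots\}\qquad\text{for a Baire generic } x\in\M.$$
Consequently, $\I(\varphi)$ is Baire generic for every $\varphi$ in an open and dense subset of $(C_c(\M),\|\cdot\|_\infty)$.
\item[$(ii)$] If $\M$ has rank one, then every dense horocycle orbit equidistributes with respect to $\mu_\M$. Consequently, the union of all the sets $\I(\varphi)$ is meagre.
\end{itemize}
In particular, historic behavior is generic in every connected component of every stratum of genus $g\geqslant2$.
\end{maintheorem}

The new statement is item $(i)$. Item $(ii)$ follows from Ratner's theorem, in the spirit of \cite{EMaMo}, and is included to show that the condition on the rank is sharp.

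\subsection{Dense orbits which equidistribute on a Teichm\"uller curve}

The two dense sets behind Theorem~\ref{t:A} are the basins of $\mu_\M$ and of the measure carried by a Teichm\"uller curve. That the second one is dense is the main point of the paper. It holds for the following curves, arithmetic or not.

\begin{definition}\label{d:adm}
A Teichm\"uller curve $\N$ contained in an orbit closure $\M$ is \emph{admissible} if:
\begin{itemize}
\item[(a)] $\N$ is not contained in an orbit closure $\M'\subsetneq\M$ of rank at least two;
\item[(b)] $\N$ contains a horizontally periodic surface whose horizontal core curves define at least two independent linear forms on a tangent space of $\M$ at that surface.
\end{itemize}
\end{definition}

When $\M$ is a component of a stratum, (b) only asks for two horizontal cylinders whose core curves are independent in homology.

\begin{maintheorem}\label{t:B}
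Let $\N$ be an admissible Teichm\"uller curve in an orbit closure $\M$.
\begin{itemize}
\item[$(i)$] There is $x\in\M$ such that $Ux$ is dense in $\M$ and $m_R(x)\to\mu_\N$ as $R\to\pm\infty$.
\item[$(ii)$] There is a sequence of closed horocycle orbits in $\M$ whose invariant probability measures converge to $\mu_\N$, and such that each non-empty open subset of $\M$ meets all but finitely many of them.
\end{itemize}
\end{maintheorem}

Thus an orbit may fill a stratum of arbitrarily large dimension while spending almost all of its time near a closed three-dimensional submanifold. Orbits which equidistribute with respect to a measure whose support does not contain them were first found in \cite{CSW}, in $\HH(1,1)$. Item $(ii)$ contrasts with the theorem of Mozes and Shah \cite{MS}, by which the supports of a convergent sequence of ergodic measures of a unipotent flow lie in small translates of the support of the limit.

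\subsection{Quadratic differentials and earthquakes}

Let $\mathcal P^1\M_g$ be the bundle of measured geodesic laminations of length one over the moduli space of closed hyperbolic surfaces of genus $g$. It carries Thurston's earthquake flow, which Mirzakhani \cite{Mi} related to the horocycle flow on quadratic differentials.

\begin{maincorollary}\label{c:C}
Let $g\geqslant2$. Each of the following flows has a continuous, compactly supported observable whose irregular set is Baire generic.
\begin{itemize}
\item[$(i)$] The horocycle flow on a connected component of a stratum, other than $\Q(2,2)$, of holomorphic quadratic differentials of genus $g$ and area one which are not squares.
\item[$(ii)$] The earthquake flow on $\mathcal P^1\M_g$.
\end{itemize}
\end{maincorollary}

\begin{remark}
The idea of shearing the cylinders of a closed horocycle in a Teichm\"uller curve, and of measuring the displacement with the Kontsevich--Zorich cocycle, is taken from \cite{CKS}. Such shears are the simplest of the tremors of \cite{CSW}, and both papers use \cite{EMM} to pass from special orbits to the whole stratum. What we add is a comparison of two rates which is available in every genus. Along typical geodesics, a class transverse to the curve grows with an exponent $\lambda<1$, by a theorem of Forni. Along a deep excursion into a cusp it can grow with exponent $1$. A displacement whose size is chosen between these two rates is invisible at most points of a long horocycle and macroscopic at a few of them.
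\end{remark}

\begin{remark}
We do not determine the whole set $\V(x)$ for a generic $x$, and we say nothing about non-arithmetic orbit closures without admissible curves. Nor do we extend to all strata the non-ergodic limits of closed horocycles found in \cite{CKS}, or the fractal orbit closures found in \cite{CSW}.
\end{remark}

Section~\ref{s:prel} fixes notation and states the results that we use. Theorems~\ref{t:B} and~\ref{t:A} are proved, in this order, in Sections~\ref{s:B} and~\ref{s:A}. Section~\ref{s:ex} contains examples, and Corollary~\ref{c:C} is deduced in Section~\ref{s:app}.

\section{Translation surfaces and their orbit closures}\label{s:prel}

\subsection{Period coordinates}

Fix a closed oriented surface $S$ and a finite set $\Sigma\subset S$. Let $\widetilde\HH$ be the space of translation structures on $S$, of any area, with zeros of the prescribed orders at $\Sigma$, up to isotopy fixing $\Sigma$. The class of $x\in\widetilde\HH$ in moduli space is denoted by $[x]$. Mapping classes $f$ of $(S,\Sigma)$ act by pull-back. This action commutes with $G$, and $[f^*x]=[x]$.

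Put $H=H^1(S,\Sigma;\R)$, let $p\colon H\to H^1(S;\R)$ be the natural map, and set $\langle v,w\rangle=\int_Sp(v)\wedge p(w)$. The period map
$$\hol=(\hol_1,\hol_2)\colon\widetilde\HH\to H\times H=H\otimes\R^2$$
is a local homeomorphism, equivariant under both actions. The area of $x$ is $\langle\hol_1x,\hol_2x\rangle$. The span of $\hol_1x$ and $\hol_2x$ is the \emph{tautological plane} of $x$. It is constant along $Gx$.

For $v\in H\otimes\R^2$, let $x+v$ be the endpoint of the lift, starting at $x$, of the path $r\mapsto\hol(x)+rv$, $r\in[0,1]$, whenever this lift exists. The map $(x,v)\mapsto x+v$ is continuous on an open set which contains all the pairs $(x,0)$. By uniqueness of lifts,
\begin{equation}\label{e:equiv}
h(x+v)=hx+hv\quad(h\in G),\qquad f^*(x+v)=f^*x+f^*v,
\end{equation}
each side being defined when the other is. We identify $v\in H$ with $(v,0)$. For such \emph{real} classes, $u_sv=v$ and $a_tv=e^tv$.

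We use the norm of \cite[\S2.2]{AGY},
$$\|v\|_x=\sup_{\xi}\frac{|v(\xi)|}{|\hol(x)(\xi)|},$$
where $\xi$ runs over the saddle connections of $x$. It is continuous in $(x,v)$ and invariant under mapping classes. Since $\|h^{-1}\|=\|h\|$ for $h\in G$,
\begin{equation}\label{e:norm}
\|v\|_{hx}\leqslant\|h\|\,\|v\|_x\qquad\text{and}\qquad\|hv\|_{hx}\leqslant\|h\|^2\|v\|_x .
\end{equation}

\begin{lemma}\label{l:close}
If $[x_j]\to q$ and $\|v_j\|_{x_j}\to0$, then $x_j+v_j$ is defined for large $j$ and $[x_j+v_j]\to q$.
\end{lemma}

\begin{proof}
Choose mapping classes $f_j$ such that $f_j^*x_j$ converges to a lift of $q$. Then $f_j^*v_j\to0$ by continuity of the norm, and \eqref{e:equiv} gives the claim.
\end{proof}

\subsection{Results that we use}

\begin{itemize}
\item[(F1)] \cite{EM}, \cite[\S2]{EMM}. Let $\M$ be an orbit closure. Near each of its points, the preimage of $\R_{>0}\M$ in $\widetilde\HH$ is a finite union of \emph{sheets} $\hol^{-1}(T\otimes\R^2)$. Here the $T\subset H$ are linear subspaces of a fixed dimension, called the tangent spaces of $\M$. This dimension is smaller for every orbit closure $\M'\subsetneq\M$. The measure $\mu_\M$ is $G$-ergodic, in the Lebesgue class, and has support $\M$. There are countably many orbit closures, and every closed $G$-invariant set is a finite union of them. If $Gx$ is dense in $\M$, then
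$$\frac1R\int_0^R\!\!\int_0^1\delta_{a_tu_sx}\,ds\,dt\longrightarrow\mu_\M\qquad\text{as }R\to+\infty.$$

\item[(F2)] The rank $\frac12\dim p(T)$ is an integer \cite{AEM}. Each stratum contains only finitely many orbit closures of rank at least two \cite[Theorem~1.5]{EFW}. An orbit closure of rank $k$ contains a horizontally periodic surface whose horizontal core curves span a $k$-dimensional subspace of $T^*$ \cite[Theorem~1.10]{W}.

\item[(F3)] A Teichm\"uller curve is the quotient of $G$ by a lattice, and square-tiled surfaces generate Teichm\"uller curves. On a surface of such a curve, the cylinders in a periodic direction have commensurable moduli \cite{V}. The action on $H^1(S;\R)$ of its group of affine diffeomorphisms, and of any subgroup of finite index, is completely reducible \cite{D,Mo}.

\item[(F4)] \cite[\S2]{F}. For every ergodic $a_t$-invariant probability measure on $\HH$, the Lyapunov exponents of the Kontsevich--Zorich cocycle on the symplectic orthogonal of the tautological plane in $H^1(S;\R)$ lie in $(-1,1)$.
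\end{itemize}

By the Mautner phenomenon, $\mu_\M$ is ergodic for $U$. Hence almost every horocycle orbit in $\M$ equidistributes with respect to $\mu_\M$ and is dense.

\section{Proof of Theorem~\ref{t:B}}\label{s:B}

Write $\nu=\mu_\N$. Fix a horizontally periodic $z\in\widetilde\HH$ with $[z]\in\N$ and a tangent space $T$ of $\M$ at $z$, as in Definition~\ref{d:adm}(b). Let
$$V=\{v\in T\colon\langle v,\hol_1z\rangle=\langle v,\hol_2z\rangle=0\}.$$
Then $T$ is the direct sum of $V$ and the tautological plane. For each $h\in G$ and every small $v\in V$, the surface $hz+v$ lies in a sheet of $\M$ and has area one, so $[hz+v]\in\M$.

An affine diffeomorphism $f$ of $z$, with derivative $Df\in G$, satisfies $f^*z=Df\,z$. These maps permute the finitely many tangent spaces at $z$. Let $\Gamma$ be a torsion-free subgroup of finite index of the affine group which preserves $T$. It also preserves $V$.

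\subsection{Two multitwists}

Let $C_i$ be the horizontal cylinders of $z$, with core curves $\gamma_i$ oriented to the right. Let $\eta_i\in H$ be the class of the form which equals $dy/\mathrm{height}(C_i)$ on $C_i$ and vanishes elsewhere. Then $\langle v,\eta_i\rangle=v(\gamma_i)$ and $\eta_i(\gamma_j)=0$. By (F3), there is $\tau\in\Gamma$ with $D\tau=u_b$, $b>0$, which acts on each $C_i$ as a power $n_i\geqslant1$ of the Dehn twist. On $H$ one has $\tau^*=1+N$, where
\begin{equation}\label{e:N}
Nv=\sum_in_i\,v(\gamma_i)\,\eta_i,\qquad N^2=0,\qquad\langle v,Nw\rangle=\sum_in_i\,v(\gamma_i)\,w(\gamma_i).
\end{equation}
The last form is symmetric and non-negative, and
\begin{equation}\label{e:kerN}
Nv=0\quad\Longleftrightarrow\quad p(Nv)=0\quad\Longleftrightarrow\quad\langle v,Nv\rangle=0.
\end{equation}
The forms $v\mapsto v(\gamma_i)$ vanish at $\hol_2z$, so their restrictions to the tautological plane are proportional. By Definition~\ref{d:adm}(b), they do not all vanish on $V$. Therefore
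$$W:=NV\neq\{0\}.$$

The next lemma is a variant of Thurston's construction \cite{T}, carried out inside $V$.

\begin{lemma}\label{l:plane}
After replacing $z$ by a point of $Uz$, there are $\tau'\in\Gamma$, numbers $b',\kappa>0$ and a plane $E\subset V$ with basis $w_1,w_2$ such that $p$ is injective on $E$, $D\tau'=u^-_{-b'}$ and, writing $(\tau')^*=1+N'$,
$$Nw_1=0,\qquad Nw_2=\kappa w_1,\qquad N'w_1=-w_2,\qquad N'w_2=0.$$
\end{lemma}

\begin{proof}
We first claim that $Nf^*W\neq\{0\}$ for some $f\in\Gamma$. Otherwise $N$ vanishes on the $\Gamma$-invariant subspace $W_1\subset p(V)$ generated by $p(W)$. By (F3), $W_1$ has an invariant complement $W_2$ in $p(V)$. Then $p(W)=Np(V)\subset W_2$, so $p(W)\subset W_1\cap W_2=\{0\}$. This contradicts \eqref{e:kerN} and proves the claim.

This $f$ does not preserve the horizontal direction, since otherwise $f^*W$ would lie in the span of the $\eta_i$, on which $N$ vanishes. Put $\tau'=f\tau f^{-1}$. Replacing $z$ by $u_sz$ changes none of $D\tau$, $N$ and $V$, and for a suitable $s$ it makes the direction fixed by $D\tau'$ vertical. As $D\tau'$ is conjugate in $G$ to $u_b$, we get $D\tau'=u^-_{-b'}$ with $b'>0$. Moreover, $N'=(f^*)^{-1}Nf^*$. Hence $(N')^2=0$, the form $\langle v,N'w\rangle$ is symmetric and non-negative, and it does not vanish identically on $W$.

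By \eqref{e:N} and \eqref{e:kerN}, the formula $(Nv,Nw):=\langle v,Nw\rangle$, for $v,w\in V$, defines an inner product on $W$. The operator $-NN'$ preserves $W$, and for $v,w\in W$ one has
$$(-NN'v,\,w)=\langle-N'v,\,w\rangle=\langle w,N'v\rangle.$$
So it is symmetric, non-negative and non-zero, and has an eigenvector $w_1\in W$ with eigenvalue $\kappa>0$. Put $w_2=-N'w_1$. The four identities follow. Finally, $\langle w_1,w_2\rangle=-\kappa\,(w_1,w_1)\neq0$, so $p(w_1)$ and $p(w_2)$ are independent.
\end{proof}

\subsection{Small displacements of expanding horocycles}

\begin{lemma}\label{l:lambda}
There is $\lambda\in[0,1)$ such that, for all $h\in G$, all $v\in V$ and Lebesgue almost every $s\in\R$,
$$\limsup_{t\to+\infty}\frac1t\log\|v\|_{a_tu_shz}\leqslant\lambda.$$
\end{lemma}

\begin{proof}
The space $V$ defines a flat bundle over the finite cover $G/D\Gamma$ of $\N$. By \eqref{e:norm}, Oseledets' theorem applies to parallel transport along $a_t$, with respect to the Haar measure. The exponents are those of the sub-bundle $V\cap\ker p$ together with those of the quotient $p(V)$. The former vanish, because mapping classes act on $\ker p$ through permutations of $\Sigma$. The latter are smaller than $1$, by (F4). So there is $\lambda\in[0,1)$ such that
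$$\mathcal G=\Big\{h\in G\colon\limsup_{t\to+\infty}\tfrac1t\log\|v\|_{a_thz}\leqslant\lambda\ \text{ for all }v\in V\Big\}$$
has full Haar measure.

If $l\in G$ is lower triangular, then $a_tla_{-t}$ stays bounded for $t\geqslant0$. So $l\mathcal G=\mathcal G$, by \eqref{e:norm}. For each $h$, the map $(l,s)\mapsto lu_sh$ is a diffeomorphism onto an open subset of $G$. By Fubini's theorem, $u_sh\in\mathcal G$ for almost every $s$.
\end{proof}

\begin{lemma}\label{l:generic}
Let $w\in V$ satisfy $p(w)\neq0$. For all but countably many small $\rho>0$, the $G$-orbit of $[z+\rho w]$ is dense in $\M$.
\end{lemma}

\begin{proof}
By (F2), the union of the orbit closures $\M'\subsetneq\M$ of rank at least two is closed. It does not contain $[z]$, by Definition~\ref{d:adm}(a). So it misses $[z+\rho w]$ for all $\rho$ in some interval $[0,\rho_0]$.

Let $\M'$ be an orbit closure which contains $[z+\rho w]$ for infinitely many $\rho\in[0,\rho_0]$. Then one of its sheets contains two points of the segment. The corresponding tangent space contains $w$, $\hol_1z$ and $\hol_2z$, whose images under $p$ are independent. So $\M'$ has rank at least two. Thus each of the countably many orbit closures of rank one contains $[z+\rho w]$ for only finitely many $\rho\in[0,\rho_0]$. For all the remaining $\rho$, the orbit closure of $[z+\rho w]$ is $\M$.
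\end{proof}

Both items of Theorem~\ref{t:B} will follow from the next statement.

\begin{proposition}\label{p:main}
Let $\ell>0$ and $\max\{\lambda,\frac13\}<\beta<1$. Let $h\in G$ have bottom row $(c,d)$ with $c>0$, and let $v\in V$ satisfy $Nv\neq0$. For large $k\in\mathbb N$ put $\varepsilon_k=e^{-(1+\beta)k\ell}$ and
$$x_k=a_{k\ell}\,[hz+\varepsilon_kv]=[a_{k\ell}hz+e^{-\beta k\ell}v]\ \in\M.$$
Then:
\begin{itemize}
\item[$(a)$] For every $L\neq0$, the measures $m_{Le^{2k\ell}}(x_k)$ converge to $\nu$ as $k\to\infty$.
\item[$(b)$] There is a sequence $k_j\to\infty$ such that each non-empty open subset of $\M$ meets $Ux_{k_j}$ for all large $j$.
\end{itemize}
\end{proposition}

\begin{proof}
$(a)$ Write $t=k\ell$ and $y_{t,s}=a_tu_shz$, and let $J$ be the interval with endpoints $0$ and $L$. By \eqref{e:equiv},
$$u_{e^{2t}s}\,x_k=[y_{t,s}+e^{-\beta t}v].$$
The arcs $\{[y_{t,s}]\colon s\in J\}$ equidistribute with respect to $\nu$ as $t\to\infty$. This is the classical consequence of the mixing of $a_t$ on a quotient of $G$ by a lattice (see \cite{EMc}). Since $\beta>\lambda$, Lemma~\ref{l:lambda} gives $\|e^{-\beta t}v\|_{y_{t,s}}\to0$ for almost every $s$.

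Fix $\varphi\in C_c(\M)$ and $\varepsilon>0$, and take a compact set $K\subset\N$ whose interior has $\nu$-measure larger than $1-\varepsilon$. By Lemma~\ref{l:close}, there is $\delta>0$ such that
$$\big|\varphi([y+v'])-\varphi([y])\big|<\varepsilon\qquad\text{whenever }[y]\in K,\ \ \|v'\|_y<\delta\ \text{ and }\ [y+v']\in\M.$$
For large $k$, the conditions $[y_{t,s}]\in K$ and $\|e^{-\beta t}v\|_{y_{t,s}}<\delta$ both hold outside a subset of $J$ of relative measure $2\varepsilon$. So the averages of $\varphi$ over the displaced arc and over the original arc differ by at most $\varepsilon+4\varepsilon\|\varphi\|_\infty$. This proves $(a)$.

\smallskip

$(b)$ Put $w=Nv$. Then $p(w)\neq0$ by \eqref{e:kerN}. Using Lemma~\ref{l:generic}, fix $\rho>0$ such that $x_*=z+\rho w$ is defined and the $G$-orbit of $[x_*]$ is dense in $\M$. We will show that $Ux_k$ passes very close to a long translate of the horocycle of $[x_*]$.

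For large $n\in\mathbb N$, the bottom row of $hu_{bn}$ is $(c,d_n)$, where $d_n=cbn+d>0$. So there is $s\in\R$ such that
$$u_s\,h\,u_{bn}=\begin{pmatrix}1/d_n&0\\c&d_n\end{pmatrix}=a_{-\log d_n}\,u^-_{c/d_n}.$$
Since $(\tau^n)^*z=u_{bn}z$ and $(\tau^n)^*v=v+nw$, it follows from \eqref{e:equiv} that
\begin{equation}\label{e:cusp}
(\tau^n)^*\big(u_s(hz+\varepsilon_kv)\big)=a_{-\log d_n}\Big(u^-_{c/d_n}z+d_n\varepsilon_k(v+nw)\Big).
\end{equation}
Take $n=n(k)=\big\lfloor\sqrt{\rho/(cb\,\varepsilon_k)}\big\rfloor$, and define
$$\xi_k=u^-_{c/d_n}z+d_n\varepsilon_k(v+nw),\qquad t_k=k\ell-\log d_n.$$
As $a_{k\ell}$ normalizes $U$, equality \eqref{e:cusp} shows that
\begin{equation}\label{e:inorbit}
a_{t_k}U[\xi_k]=Ux_k.
\end{equation}

By the choice of $n$, we have $d_n\varepsilon_k=O(1/n)$ and $nd_n\varepsilon_k=\rho+O(1/n)$. Hence $\xi_k\to x_*$, and for large $k$ we may write $\xi_k=x_*+\Delta_k$ with $\Delta_k\in H\otimes\R^2$ and $\|\Delta_k\|_{x_*}=O(1/n)$. Moreover,
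$$\log n=\tfrac{1+\beta}2\,k\ell+O(1),\qquad t_k=\tfrac{1-\beta}2\,k\ell+O(1).$$
Since $\beta<1$, the sequence $t_k$ tends to $+\infty$ with bounded gaps. Since $\beta>\frac13$, the second inequality in \eqref{e:norm} gives, uniformly in $s\in[0,1]$,
\begin{equation}\label{e:error}
\|a_{t_k}u_s\Delta_k\|_{a_{t_k}u_sx_*}=O\big(e^{2t_k}/n\big)=O\big(e^{(1-3\beta)k\ell/2}\big)\longrightarrow0.
\end{equation}

Let $q\in\M$ have a dense horocycle orbit. By the last assertion of (F1), there are $r_j\to+\infty$ and $s_j\in[0,1]$ with $a_{r_j}u_{s_j}[x_*]\to q$. Choose $k_j\to\infty$ such that $t_{k_j}-r_j$ is bounded and, passing to a subsequence, converges to some $r\in\R$. Then $a_{t_{k_j}}u_{s_j}[x_*]\to a_rq$. By \eqref{e:error} and Lemma~\ref{l:close}, also
$$a_{t_{k_j}}u_{s_j}[\xi_{k_j}]\longrightarrow a_rq.$$
These points belong to $Ux_{k_j}$, by \eqref{e:inorbit}. Their limit has a dense horocycle orbit, because $Ua_rq=a_rUq$. Now $(b)$ follows from the continuity of the flow.
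\end{proof}

\subsection{End of the proof}\label{ss:end}

\noindent$(i)$ For $m\in\mathbb N$, let $\sigma=\tau^m(\tau')^{-m}\in\Gamma$. By Lemma~\ref{l:plane}, the derivative of $\sigma$ and the matrix of $\sigma^*=(1-mN')(1+mN)$ on $E$ are
$$D\sigma=\begin{pmatrix}1+m^2bb'&mb\\mb'&1\end{pmatrix},\qquad\sigma^*|_E=\begin{pmatrix}1&m\kappa\\m&1+m^2\kappa\end{pmatrix}.$$
Define $\ell,\beta>0$ by
$$2\cosh\ell=2+m^2bb',\qquad2\cosh(\beta\ell)=2+m^2\kappa.$$
Both $\ell$ and $\beta\ell$ equal $2\log m+O(1)$. So we can fix $m$ such that $\beta>\max\{\lambda,\frac13\}$.

Choose $h\in G$ with $h\,D\sigma\,h^{-1}=a_\ell$. Since $D\sigma$ is not upper triangular, the lower left entry of $h$ is non-zero. Replacing $h$ by $-h$ if necessary, we assume that it is positive. We have $\sigma^*(hz)=a_\ell hz$, so $[hz]$ lies on a closed orbit of $a_t$. Over this orbit, the exponents of the Kontsevich--Zorich cocycle on $p(E)$ are $\pm\beta$. Hence $\beta<1$, by (F4).

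Let $v\in E$ be an eigenvector of $\sigma^*$ with eigenvalue $e^{-\beta\ell}$, so small that $x=[hz+v]$ is defined and lies in $\M$. It is not a multiple of $w_1$, so $Nv\neq0$, and Proposition~\ref{p:main} applies. Here
$$x_k=[a_{k\ell}hz+e^{-\beta k\ell}v]=\big[(\sigma^k)^*(hz+v)\big]=x\qquad\text{for every }k.$$
By item $(b)$, the orbit $Ux$ is dense in $\M$. By item $(a)$, for each $\varphi\in C_c(\M)$ the functions $L\mapsto\int\varphi\,dm_{Le^{2k\ell}}(x)$ converge pointwise to $\int\varphi\,d\nu$. They are uniformly Lipschitz on $\{1\leqslant|L|\leqslant e^{2\ell}\}$, so the convergence is uniform there. Therefore $m_R(x)\to\nu$ as $R\to\pm\infty$.

\smallskip

\noindent$(ii)$ Apply Proposition~\ref{p:main} with $\ell=1$, any $\beta\in(\max\{\lambda,\frac13\},1)$,
$$h=(D\tau')^{-1}=u^-_{b'}\qquad\text{and}\qquad v=\big((\tau')^{-1}\big)^*w_1=w_1+w_2,$$
noting that $Nv=\kappa w_1\neq0$. In this case $[hz+\varepsilon_kv]=[z+\varepsilon_kw_1]$. This point is fixed by $u_b$, because $\tau^*w_1=w_1$ gives
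$$u_b(z+\varepsilon_kw_1)=\tau^*(z+\varepsilon_kw_1).$$
So $Ux_k$ is a closed horocycle, and its invariant probability measure is $m_{be^{2k}}(x_k)$. Items $(a)$ and $(b)$ show that the orbits $Ux_{k_j}$ have the required properties.
\hfill$\square$

\section{Proof of Theorem~\ref{t:A}}\label{s:A}

We start with the existence of admissible curves.

\begin{lemma}\label{l:exist}
Let $\M$ be an arithmetic orbit closure of rank at least two. Then the union of its admissible Teichm\"uller curves is dense in $\M$. In particular, there are infinitely many of them.
\end{lemma}

\begin{proof}
Let $\mathcal Z$ be a finite union of orbit closures properly contained in $\M$. By (F1), it suffices to find an admissible curve which is not contained in $\mathcal Z$. By (F2), we may assume that $\mathcal Z$ contains all the orbit closures $\M'\subsetneq\M$ of rank at least two.

Use (F2) again to find a horizontally periodic surface $x$, in a sheet of $\M$ with tangent space $T$, whose core curves $\gamma_i$ define at least two independent forms on $T$. Both $T$ and
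$$T_0=\{v\in T\colon v(\gamma_i)=0\text{ for all }i\}$$
are defined over $\mathbb Q$, and $\hol(x)\in T\times T_0$. Every surface close to $x$ with periods in $T\times T_0$ lies in the same sheet and has horizontal cylinders with core curves $\gamma_i$.

Near $x$, the preimage of $\R_{>0}\mathcal Z$ is contained in finitely many sheets whose tangent spaces $T'$ satisfy $\dim T'<\dim T$. Each $T'\times T'$ meets $T\times T_0$ in a proper subspace. So there is a surface near $x$, with rational periods in $T\times T_0$, which lies in none of these sheets. This surface is square-tiled, hence horizontally periodic. After rescaling, it generates an admissible Teichm\"uller curve disjoint from $\mathcal Z$.
\end{proof}

The next two lemmas hold for any flow as in the Introduction. The first is the elementary form of Theorem~\ref{t:CCSV} in which the limit measure is prescribed.

\begin{lemma}\label{l:baire}
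For every probability measure $m$ on $Y$, the set $\{y\in Y\colon m\in\V(y)\}$ is an invariant $G_\delta$ set. Hence it is Baire generic as soon as it is dense.
\end{lemma}

\begin{proof}
Invariance is clear. If $\operatorname{dist}$ is a metric for the weak$^*$ topology, then this set equals
$$\bigcap_{n\geqslant1}\ \bigcup_{R\geqslant n}\{y\in Y\colon\operatorname{dist}(m_R(y),m)<1/n\}.\qedhere$$
\end{proof}

\begin{lemma}\label{l:lift}
Let $\mu$ be an ergodic probability measure on $Y$, and let $\pi\colon Y\to Y'$ be a continuous map which sends $\mu$-null sets to $\pi_*\mu$-null sets. Then $\mu$ is the only invariant probability measure $m$ with $\pi_*m=\pi_*\mu$.
\end{lemma}

\begin{proof}
If $\mu(A)=0$, then $m(A)\leqslant\pi_*m(\pi(A))=0$. So $m\ll\mu$, and $m=\mu$ by ergodicity.
\end{proof}

We can now prove Theorem~\ref{t:A}.

\smallskip

\noindent$(i)$ Let $\N_1,\N_2,\dots$ be the admissible curves in $\M$. By Lemma~\ref{l:exist}, they are infinitely many and their union is dense. The points which equidistribute with respect to $\mu_\M$ are dense in $\M$. So are those which equidistribute with respect to $\mu_{\N_j}$, for each $j$, by Theorem~\ref{t:B}$(i)$. By Lemma~\ref{l:baire}, a Baire generic point $x$ has all these measures in $\V(x)$. Such a point lies in $\I(\varphi)$ whenever $\int\varphi\,d\mu_\M\neq\int\varphi\,d\mu_{\N_1}$, which is an open and dense condition on $\varphi$.

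\smallskip

\noindent$(ii)$ Label the zeros of the surfaces, and let $n$ be their number. This replaces $\M$ by a finite cover, with its own ergodic measure $\mu$ in the Lebesgue class. A dense horocycle orbit lifts to an orbit whose closure has positive measure, and which is therefore dense. So we may work in the cover, which we still call $\M$.

The plane $p(T)$ is rational and is spanned by $p(\hol_1x)$ and $p(\hol_2x)$. Hence the absolute periods of $x$ form a lattice $\Lambda(x)\subset\R^2$, whose covolume is constant on $\M$. Send $x$ to the torus $\R^2/\Lambda(x)$, rescaled to area one and marked with the images of the zeros. This defines a continuous $G$-equivariant map
$$\pi\colon\M\longrightarrow\big(G\ltimes\R^{2(n-1)}\big)\big/\big(\mathrm{SL}_2(\mathbb Z)\ltimes\mathbb Z^{2(n-1)}\big),$$
which is an immersion on each sheet.

Let $X$ be the closure of $\pi(\M)$. If $Ux$ is dense in $\M$, then $U\pi(x)$ is dense in $X$. By Ratner's theorem \cite{Ra}, $X$ is then a homogeneous submanifold, and $\pi(x)$ equidistributes with respect to its homogeneous measure $m$. Taking $x$ typical for $\mu$ shows that $m=\pi_*\mu$. As $m$ is smooth, $\dim X=\dim\M$, and $\pi$ sends null sets to null sets.

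Now let $x$ be any point with a dense orbit. By the non-divergence theorem of Minsky and Weiss \cite{MW}, every weak$^*$ limit of $m_R(x)$ is a probability measure. It is invariant and projects to $m$, so it equals $\mu$ by Lemma~\ref{l:lift}. The last assertion of $(ii)$ follows, since the points with a dense orbit form a dense $G_\delta$ set.
\hfill$\square$

\section{Examples}\label{s:ex}

The orbits in Theorem~\ref{t:B}$(i)$ are explicit, as the first example shows.

\begin{example}
Let $z\in\HH(2)$ be the L-shaped surface made of three equal squares, and let $\N$ be its Teichm\"uller curve. It has two horizontal cylinders, with independent core curves. A proper orbit closure in $\HH(2)$ has $\dim T\leqslant3$, hence rank one. So $\N$ is admissible.

The horizontal and vertical multitwists $\tau$ and $\tau'$ have $b=b'=2$, and twist the long cylinder once and the short one twice. In the basis $\eta_1,\eta_2$ given by the long and the short horizontal cylinders,
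$$-NN'=\begin{pmatrix}3&1\\2&2\end{pmatrix}.$$
The eigenvalue $4=bb'$ belongs to the tautological class $\eta_1+\eta_2$. The other one is $\kappa=1$, with eigenvector $w_1=\eta_1-2\eta_2$. For $\sigma=\tau(\tau')^{-1}$ we get $2\cosh\ell=6$ and $2\cosh(\beta\ell)=3$, that is, $\beta\approx0.546$. In $\HH(2)$ one may take $\lambda=\frac13$ \cite{B}, so the argument of Subsection~\ref{ss:end} applies with $m=1$.

Thus take a surface on the closed geodesic of the pseudo-Anosov map $\sigma$, normalized so that $\sigma$ acts as $a_\ell$. Change its horizontal periods by any small non-zero eigenvector of $\sigma^*$ with eigenvalue $(3-\sqrt5)/2$. The horocycle orbit of the resulting surface is dense in $\HH(2)$ and equidistributes on $\N$.
\end{example}

\begin{example}
The regular octagon also has two parallel cylinders with independent core curves, so the curve studied in \cite{CKS} is admissible in $\HH(2)$. By Theorem~\ref{t:B} and Lemma~\ref{l:baire}, its measure is the limit distribution of a dense orbit, and belongs to $\V(x)$ for a Baire generic $x\in\HH(2)$.
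\end{example}

\section{Applications}\label{s:app}

We now prove the two items of Corollary~\ref{c:C}.

\smallskip

\noindent\textbf{Application 1: quadratic differentials.} Let $\Q$ be a component as in item $(i)$, let $\mu_\Q$ be its normalized Masur--Veech measure, and let $n$ be the number of zeros of odd order. The orientation double cover defines a proper $G$-equivariant map $\pi$ from $\Q$ onto an orbit closure $\M$ of translation surfaces. The tangent space of $\M$ is the anti-invariant part of the relative cohomology. In period coordinates $\pi$ is a linear isomorphism onto it, so $\pi$ preserves null sets and $\pi_*\mu_\Q=\mu_\M$.

Hence $\M$ is arithmetic. By the Riemann--Hurwitz formula its rank is $g-1+n/2$. This is at least two, because $\Q(2,2)$ is the only non-empty stratum with $g=2$ and $n=0$.

By Theorem~\ref{t:A}, there are $q\in\Q$ and a Teichm\"uller curve $\N\subset\M$ such that $\V(\pi(q))$ contains $\mu_\M$ and $\mu_\N$. Since $\pi$ is proper, $\V(q)$ contains invariant probability measures which project to each of them. The first one is $\mu_\Q$, by Lemma~\ref{l:lift}. Call the second one $\nu$. Then
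\begin{equation}\label{e:two}
\{\mu_\Q,\nu\}\subset\V(q),\qquad\pi_*\nu=\mu_\N,\qquad\nu\neq\mu_\Q.
\end{equation}
The orbit of $q$ is dense, because $\mu_\Q$ has full support. By Lemma~\ref{l:baire}, both measures belong to $\V(q')$ for a Baire generic $q'\in\Q$. Any $\varphi\in C_c(\Q)$ which distinguishes them has a Baire generic irregular set.

\smallskip

\noindent\textbf{Application 2: the earthquake flow.} Let $\Q^1\M_g$ be the moduli space of all holomorphic quadratic differentials of genus $g$ and area one. We use two results of Calderon and Farre, the first of which extends Mirzakhani's conjugacy \cite{Mi}.
\begin{itemize}
\item \cite{CF1}. There is a Borel bijection $\mathcal O\colon\mathcal P^1\M_g\to\Q^1\M_g$ which conjugates the earthquake flow to the horocycle flow. It sends Mirzakhani's measure, which has full support, to the Masur--Veech measure of the principal stratum.
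\item \cite{CF2}. Suppose that probability measures $m_j$ on $\Q^1\M_g$ converge to a probability measure $m$, and that $m$-almost no differential has a horizontal saddle connection. Then $\mathcal O^{-1}_*m_j\to\mathcal O^{-1}_*m$.
\end{itemize}

Let $\Q$ be the principal stratum, and take $q$ and $\nu$ as in \eqref{e:two}. A surface has only countably many saddle connections, and $\mu_\M$ and $\mu_\N$ are invariant under rotations. So both give measure zero to the surfaces with a horizontal saddle connection, and the same is true of $\mu_\Q$ and $\nu$.

Therefore the empirical measures of the earthquake orbit of $\mathcal O^{-1}(q)$ accumulate on the distinct probability measures $\mathcal O^{-1}_*\mu_\Q$ and $\mathcal O^{-1}_*\nu$. The first has full support, so this orbit is dense. By Lemma~\ref{l:baire}, a Baire generic earthquake orbit accumulates on both measures. It has historic behavior for every observable which distinguishes them.
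\hfill$\square$

\end{document}
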